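\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,bbm,mathrsfs}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}
\usepackage{hyperref}

\title{Operads, hairy graph complexes, and the unstable homology of derivations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{rem*}{Remark}
\newtheorem{nota}[thm]{Notation}

\newcommand{\kk}{\mathbbm{k}}
\newcommand{\zed}{\mathbb{Z}}
\newcommand{\rat}{\mathbb{Q}}
\newcommand{\nat}{\mathbb{N}}
\newcommand{\opd}{\mathscr{O}}
\newcommand{\sym}{\mathfrak{S}}
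\newcommand{\fb}{\mathsf{FB}}
\newcommand{\tfb}{\fb\times\fb}
\newcommand{\dwb}{\mathsf{dwb}}
\newcommand{\dwbtw}{(\kk\dwb)_-}
\newcommand{\der}{\mathrm{Der}}
\newcommand{\sder}{\mathrm{SDer}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ext}{\mathrm{Ext}}
\renewcommand{\hom}{\mathrm{Hom}}
\newcommand{\sgn}{\mathsf{sgn}}
\newcommand{\tr}{\mathrm{Tr}}
\newcommand{\lie}{\mathsf{Lie}}
\newcommand{\ass}{\mathsf{Ass}}
\newcommand{\com}{\mathsf{Com}}
\newcommand{\schur}{\mathbf{S}}
\newcommand{\kz}{\mathscr{K}}
\newcommand{\Bw}{B^{\mathrm{w}}}
\newcommand{\IA}{\mathrm{IA}}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $\opd$ be an operad over a field of characteristic zero. By work of Dotsenko and of Powell, the homology of the Lie algebra $\der(\opd(V))$, and of its wheeled variant, is given by hairy graph homology when $\dim V$ tends to infinity. We treat each finite dimension $n=\dim V$. Every isotypic component of the Chevalley-Eilenberg complex has an explicit resolution by hairy graph complexes, one for each partition. This gives the optimal stable range for every irreducible representation of $\GL(V)$.

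For a class of binary operads that contains the Lie, associative and commutative operads, we deduce that the homology in degrees at most $n/4$ is stable up to a weight of order $n^{3/2}$. In particular, the rational cokernel of the Johnson homomorphism of $\mathrm{Aut}(F_n)$ is the space of cyclic words in degrees from $2$ to about $\sqrt{2}\,n^{3/2}$; this was known up to degree $n-2$. Free operads show that the exponent $3/2$ is optimal for this class, so that in general there is no stable range independent of the weight.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $\kk$ be a field of characteristic zero, $\opd$ an operad without unit in $\kk$-vector spaces, and $V$ a vector space of finite dimension $n\geq 1$. Two Lie algebras are attached to these data. The first is $\der(\opd(V))=V^\sharp\otimes\opd(V)$; if $\opd$ is the augmentation ideal of a unital operad, this consists of the positive derivations of the free algebra on $V$. The second is the DG Lie algebra
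$$
\der(\opd(V))\oplus s^{-1}|\partial\opd(V)|,
$$
whose differential is the divergence. We refer to these as the {\em plain} and the {\em wheeled} case. In either case, $C(V)$ denotes the Chevalley-Eilenberg complex.

Dotsenko \cite{Dot} expressed the stable homology of $C(V)$ in terms of the wheeled bar construction. Powell \cite[Theorems 4 and 5]{Pow} identified $C(V)$ as a Koszul complex for the downward walled Brauer category, and showed that the weak stabilization of its homology is dual to the homology of the (wheeled) {\em hairy flow-graph complex} $G$. These identifications concern the limit $n\rightarrow\infty$. For finite $n$, \cite[Theorem 6]{Pow} provides a spectral sequence, but its input is a further family of $\ext$-modules. For operads whose wheeled completion is Koszul, Dotsenko obtains the explicit range of weights less than $n/3$.

We address the following questions: how is $C(V)$ recovered from $G$ for a given $n$? how large must $n$ be for the two to have the same homology? can $n$ be chosen independently of the weight?

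The irreducible rational representations $V_{\lambda,\mu}$ of $\GL(V)$ are indexed by pairs of partitions with $\ell(\lambda)+\ell(\mu)\leq n$. Write $C_{\lambda,\mu}(V)$ for the multiplicity complex of $V_{\lambda,\mu}$ in $C(V)$. Likewise, for {\em any} partitions $\alpha$ and $\beta$, write $G_{\alpha,\beta}$ for the component of $G$ on which the input hairs have symmetry type $\alpha$ and the output hairs have type $\beta$; this does not depend on $V$. Contraction of tensors gives a trace map $\tr\colon C_{\lambda,\mu}(V)\rightarrow G_{\lambda,\mu}$.

Let $h(t)$ be the number of entries $\geq -t$ in the highest weight of $V_{\lambda,\mu}$. For a partition $\nu$, define $\lambda[\nu]$ and $\mu[\nu]$ by their column lengths:
\begin{equation}
\label{eqn:modify}
\lambda[\nu]'_i=\nu'_i+h(\nu'_i-i),
\qquad
\mu[\nu]'_j=\nu_j+n-h(j-1-\nu_j).
\end{equation}
The first question is answered by Theorem \ref{thm:resolution}:

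\begin{THM}
\label{THM:resolution}
For all $\opd$, $n$, $\lambda$, $\mu$, in both the plain and the wheeled case, there is an exact sequence of complexes, natural in $\opd$:
$$
0\rightarrow C_{\lambda,\mu}(V)\stackrel{\tr}{\longrightarrow}G_{\lambda,\mu}
\rightarrow\bigoplus_{|\nu|=1}G_{\lambda[\nu],\mu[\nu]}
\rightarrow\bigoplus_{|\nu|=2}G_{\lambda[\nu],\mu[\nu]}\rightarrow\cdots.
$$
If $\opd$ is graded by positive weights, this gives a spectral sequence, finite in each weight,
$$
E^1_{-p,q}=\bigoplus_{|\nu|=p}H_q(G_{\lambda[\nu],\mu[\nu]})\ \Rightarrow\ H_{q-p}(C_{\lambda,\mu}(V)).
$$
\end{THM}

Thus hairy graph homology is the only input for the unstable homology. The representation theory behind this is known: the rule (\ref{eqn:modify}) is a form of the modification rule in the work of Sam, Snowden and Weyman \cite{SSW} (see Remark \ref{rem:credit}). What is new is its application to the graph complexes, and the consequences below.

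The usual appeal to invariant theory gives stability in homological degree $d$ when $n>d+|\lambda|$. The true range depends on $\lambda$ only through its number of rows (Theorem \ref{thm:range} and Proposition \ref{prop:optimal}):

\begin{THM}
\label{THM:range}
Set $D:=n-\ell(\lambda)-\ell(\mu)+|\mu|$. For every $\opd$, the map $H_d(C_{\lambda,\mu}(V))\rightarrow H_d(G_{\lambda,\mu})$ is bijective for $d<D$ and surjective for $d=D$.

This is optimal for every triple $(n,\lambda,\mu)$. There is an operad for which the wheeled map is not injective in degree $D$, and one for which the plain map is not surjective in degree $D+1$.
\end{THM}

A partition of $n$ can have $n$ rows, so Theorem \ref{THM:range} alone only gives a linear range of weights. For binary operads one can go much further. Give $\opd(m)$ the weight $m-1$, and let $N(k)$ be the dimension of $(\opd(2)\otimes\sgn_2)\otimes_{\sym_2}(\kk^k)^{\otimes2}$. For $\lie$, $\ass$ and $\com$, this is respectively $k(k+1)/2$, $k^2$ and $k(k-1)/2$. In Definition \ref{defn:narrow} we call a binary operad {\em narrow} if its bar homology satisfies a bound on numbers of rows. The three classical operads are narrow, in both the plain and the wheeled case. Our main result is Theorem \ref{thm:binary}:

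\begin{THM}
\label{THM:binary}
Let $\opd$ be narrow and suppose that $n>3d+N(k)$, where $d,k\in\nat$. Then the trace map is an isomorphism on homology in degrees $\leq d$ whenever $\lambda_{n-d}\leq k$. In particular, the homology of $C(V)$ in degrees $\leq d$ is given by hairy graph homology in all weights
$$
w<(k+1)(n-d)-d.
$$
\end{THM}

Since $N(k)$ is quadratic in $k$, this is a range of order $n^{3/2}$ for all $d\leq n/4$. The proof exploits the fact that an unstable class forces many vertices of a graph to occupy a small exterior algebra.

Consider the Lie operad. Here $\der(\lie(V))$ is the Lie algebra of positive derivations of the free Lie algebra, $|\partial\lie(V)|$ is the space of cyclic words, and the divergence is the trace map of Satoh \cite{Sat}. Write $\sder$ for the kernel of the divergence and $\mathrm{gr}^w\IA_n$ for the $w$th quotient of the Andreadakis-Johnson filtration of $\mathrm{Aut}(F_n)$. Section \ref{sect:lie} proves:

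\begin{COR}
\label{COR:lie}
Let $V=\rat^n$, where $n>3+k(k+1)/2$, and let $2\leq w<(k+1)(n-1)-1$. Then:
\begin{enumerate}
\item the Johnson homomorphism and the divergence form an exact sequence
$$
0\rightarrow\mathrm{gr}^w\IA_n\otimes\rat\rightarrow\der(\lie(V))_w\rightarrow|\partial\lie(V)|_w\rightarrow0;
$$
\item $\mathrm{gr}^w\IA_n\otimes\rat$ is spanned by the $w$th term of the lower central series of $\IA_n$;
\item the weight $w$ part of the abelianization of $\der(\lie(V))$ is $S^wV$.
\end{enumerate}
\end{COR}

For $w\leq n-2$, the first two statements are due to Satoh \cite{Sat}, Darn\'e \cite{Dar}, and Massuyeau and Sakasai \cite{MS}; this is the range recorded in the recent survey \cite{Kun}. The third was conjectured by Morita, and proved in the same range by Morita, Sakasai and Suzuki \cite{MSS}. The range above is asymptotic to $\sqrt2\,n^{3/2}$. For $n=10$ it is $w\leq34$ in place of $w\leq8$, and for $n=100$ it is $w\leq1384$ in place of $w\leq98$.

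One would like to remove the bound on the weight altogether. This is possible for $\com$ in the plain case (Corollary \ref{cor:rows}), but it is false for narrow operads in general (Theorem \ref{thm:sharp}):

\begin{THM}
\label{THM:sharp}
Let $\opd$ be the free operad on a finite-dimensional space of binary operations, and consider the wheeled case. Then $\opd$ is narrow and $H_0(G)$ vanishes in positive weights. If $n=N(k)\geq1$, the least positive weight in which $H_0(C(V))\neq0$ is exactly $kn$.
\end{THM}

Thus, for $d=0$, the range of Theorem \ref{THM:binary} is attained in infinitely many dimensions. This includes the free operad on one antisymmetric operation, which has the same function $N$ as $\lie$.

\begin{rem*}
We do not decide whether the Lie operad itself has a stable range independent of the weight, for example whether Corollary \ref{COR:lie} holds for all $w\geq 2$ once $n$ is large. By Theorem \ref{THM:sharp}, this cannot follow from narrowness alone. Also, our results on $\mathrm{Aut}(F_n)$ are rational, whereas those of Satoh and Darn\'e are integral.
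\end{rem*}

\tableofcontents

\section{Background}
\label{sect:background}

This section fixes notation and states the results of \cite{Pow} that we use.

\subsection{Partitions and Schur functors}

\begin{nota}
For a partition $\alpha$, we write $\alpha'$ for its conjugate, $\ell(\alpha)$ for its number of rows, $S^\alpha$ for the Specht module and $\schur_\alpha$ for the Schur functor. The number of boxes in the first $k$ columns is
$$
c_k(\alpha):=\alpha'_1+\cdots+\alpha'_k.
$$
Vector space duality is written $(-)^\sharp$. The representation $V_{\lambda,\mu}$ has highest weight $(\lambda_1,\lambda_2,\ldots,0,\ldots,0,\ldots,-\mu_2,-\mu_1)\in\zed^n$.
\end{nota}

By the Littlewood-Richardson rule, if $\schur_\alpha$ occurs in $\schur_\xi\otimes\schur_\eta$, then
\begin{equation}
\label{eqn:LR}
\xi\subseteq\alpha,\qquad\ell(\alpha)\leq\ell(\xi)+\ell(\eta),\qquad c_k(\alpha)\leq c_k(\xi)+c_k(\eta).
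\end{equation}

Let $\fb$ be the category of finite sets and bijections. The Schur functor of a $\kk\fb$-module $F$ is written $U\mapsto F(U)$. We say that $F$ {\em has at most $r$ rows} if each $\schur_\eta$ occurring in it satisfies $\ell(\eta)\leq r$. For a $\kk(\tfb)$-module $X$, set
$$
[X]_{\alpha,\beta}:=\hom_{\sym_{|\alpha|}\times\sym_{|\beta|}}\big(S^\alpha\boxtimes S^\beta,X(|\alpha|,|\beta|)\big),
\qquad
X[U,W]:=\bigoplus_{\alpha,\beta}[X]_{\alpha,\beta}\otimes\schur_\alpha U\otimes\schur_\beta W.
$$
The functor $X\mapsto X[U,W]$ takes the Day convolution $\circledcirc$ to the tensor product. Symmetric and exterior algebras for $\circledcirc$ are written $S^*_\circledcirc$ and $\Lambda^*_\circledcirc$.

\subsection{Modules over the downward walled Brauer category}
\label{subsect:dwb}

The category $\dwb$ has pairs of finite sets as objects; we use the skeleton of pairs $(a,b)\in\nat^2$. A morphism $(a+t,b+t)\rightarrow(a,b)$ consists of $t$ disjoint pairs, each having one element in each set, together with bijections from the unpaired elements to the target. The mixed tensors $T^{a,b}(V)=V^{\otimes a}\otimes(V^\sharp)^{\otimes b}$ form a $\kk\dwb$-module $T(V)$, on which pairs act by contraction.

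The simple $\kk\dwb$-modules are the modules $S^{\alpha,\beta}=S^\alpha\boxtimes S^\beta$, each supported on one object. The module $I^{a,b}:=\kk^{\dwb(-,(a,b))}$ is injective, and its multiplicity space
$$
I^{\alpha,\beta}:=\hom_{\sym_a\times\sym_b}(S^\alpha\boxtimes S^\beta,I^{a,b}),\qquad(a,b)=(|\alpha|,|\beta|),
$$
is the injective envelope of $S^{\alpha,\beta}$. It is supported on the objects $(a+t,b+t)$, where its value is induced from $S^\alpha\boxtimes S^\beta\boxtimes\kk\sym_t$.

Finitely generated $\kk\dwb$-modules are finite-dimensional. Hence direct sums of injectives are injective, and every module is an essential extension of its socle. It follows that the $p$th term of the minimal injective resolution of a module $X$ is
\begin{equation}
\label{eqn:minimal}
\bigoplus_{\alpha,\beta}\ext^p_{\kk\dwb}(S^{\alpha,\beta},X)\otimes I^{\alpha,\beta}.
\end{equation}

Let $P$ be the $\kk(\tfb)$-module with value $\kk$ on $(1,1)$ and zero elsewhere. The Koszul complex of $X$ is $\Lambda^*_\circledcirc P\circledcirc X$. Its differential is the sum over all ways of contracting a pair in $X$ and recording that pair in $\Lambda^*_\circledcirc P$. The Koszul property of $\kk\dwb$ \cite[Section 7.4]{Pow} gives
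\begin{equation}
\label{eqn:koszul}
\ext^p_{\kk\dwb}(S^{\alpha,\beta},X)\cong\big[H^p(\Lambda^*_\circledcirc P\circledcirc X)\big]_{\alpha,\beta}.
\end{equation}

\subsection{The complexes associated to an operad}
\label{subsect:complexes}

Let $\dwbtw$ be the twisted linearization of $\dwb$, in which the contractions of disjoint pairs anticommute. For a $\kk\dwb$-module $X$ and a $\dwbtw$-module $M$, there is a complex
$$
\kz(X,M):=\bigoplus_{a,b}X(a,b)\otimes_{\sym_a\times\sym_b}M(a,b),
$$
graded homologically by $b$. The differential is the sum over all pairs of the simultaneous contraction in $X$ and in $M$. The functor $\kz(-,M)$ is exact and preserves direct sums.

Regard $\opd$ as a $\kk(\tfb)$-module supported on the objects $(m,1)$, and the commutator quotient $|\partial\opd|$ as one supported on the objects $(m,0)$. By \cite[Theorem 3]{Pow}, partial composition gives a $\dwbtw$-module structure on
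$$
M=\Lambda^*_\circledcirc\opd\quad\text{(plain case)},
\qquad
M=\Lambda^*_\circledcirc\opd\circledcirc S^*_\circledcirc|\partial\opd|\quad\text{(wheeled case)}.
$$
By \cite[Theorem 4]{Pow}, there is a $\GL(V)$-equivariant isomorphism of complexes $C(V)\cong\kz(T(V),M)$. The hairy flow-graph complex is $G(a,b):=\kz(I^{a,b},M)$. We set
\begin{equation}
\label{eqn:CG}
C_{\lambda,\mu}(V):=\hom_{\GL(V)}(V_{\lambda,\mu},C(V)),
\qquad
G_{\alpha,\beta}:=[G]_{\alpha,\beta}=\kz(I^{\alpha,\beta},M).
\end{equation}
Note that $G_{\alpha,\beta}$ vanishes in degrees less than $|\beta|$.

The complex $G(a,b)$ is spanned by directed graphs with $a$ input hairs and $b$ output hairs \cite[Section 12.2]{Pow}. A vertex either has one output, is decorated by $\opd$ and has degree one, or (in the wheeled case only) has no output, is decorated by $|\partial\opd|$ and has degree zero. The differential contracts edges. A connected graph has at most one output hair. Those with one span the bar construction $B$ of $\opd$. Those with none span a complex $\Bw$, the wheeled part of the wheeled bar construction of \cite{Dot}, formed from $\opd$ with zero traces in the plain case and from its wheeled completion in the wheeled case. Decomposing graphs into components gives
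\begin{equation}
\label{eqn:components}
H_*(G)[U,W]\cong S^*\big(H_*(B)(U)\otimes W\ \oplus\ H_*(\Bw)(U)\big),
\end{equation}
where $S^*$ is the free graded-commutative algebra.

We always have $H_0(\Bw)=0$. Indeed, $\Bw_0$ is zero in the plain case. In the wheeled case it is $|\partial\opd|$, every element of which is the boundary of a sum of graphs with one vertex and one loop.

\section{Resolving the mixed tensors}
\label{sect:resolve}

In this section we determine the minimal injective resolution of the $\kk\dwb$-module
$$
R^{\lambda,\mu}:=\hom_{\GL(V)}(V_{\lambda,\mu},T(V)).
$$
The triple $(n,\lambda,\mu)$ is fixed, with $\ell(\lambda)+\ell(\mu)\leq n$.

\subsection{The modified partitions}

The function $h\colon\zed\rightarrow\{0,\ldots,n\}$ of the Introduction is non-decreasing, and is given by
$$
h(-i)=\lambda'_i,\qquad h(j-1)=n-\mu'_j\qquad(i,j\geq1).
$$
Hence (\ref{eqn:modify}) defines partitions, with $\lambda[\emptyset]=\lambda$ and $\mu[\emptyset]=\mu$. We abbreviate $\lambda[(1)]$ and $\mu[(1)]$ to $\lambda[1]$ and $\mu[1]$.

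\begin{defn}
The {\em defect} of a partition $\nu$ is
$$
u(\nu):=|\mu[\nu]|-|\nu|=\sum_{j\geq1}\big(n-h(j-1-\nu_j)\big).
$$
\end{defn}

\begin{lem}
\label{lem:combinatorics}
Let $\nu$ be a non-empty partition, and set $k=\nu_1$ and $u=u(\nu)$. Then:
\begin{enumerate}
\item $u\geq D=n-\ell(\lambda)-\ell(\mu)+|\mu|$, with equality for $\nu=(1)$;
\item $\lambda'_k\geq n-u$;
\item $c_k(\lambda[\nu])\geq|\nu|+k(n-u)$;
\item $c_N(\mu[\nu])\leq Nk+u$ for all $N\in\nat$.
\end{enumerate}
\end{lem}

\begin{proof}
The terms of the sum defining $u(\nu)$ are non-negative, and they are non-decreasing functions of $\nu$. For $\nu=(1)$, the first term is $n-\ell(\lambda)$ and the others are $\mu'_2,\mu'_3,\ldots$. This gives (1). In general the first term is $n-\lambda'_k$, which gives (2).

For $i\leq k$ we have $h(\nu'_i-i)\geq h(-k)=\lambda'_k$, and $\nu'_1+\cdots+\nu'_k=|\nu|$. Thus (3) follows from (2). Finally, (4) follows on summing the second formula of (\ref{eqn:modify}) over $j\leq N$, since $\nu_j\leq k$.
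\end{proof}

\subsection{The resolution}

We use two classical results. Skew Howe duality \cite{How} is the decomposition
$$
\Lambda^*(V\otimes Y)\cong\bigoplus_\theta\schur_\theta V\otimes\schur_{\theta'}Y.
$$
Kostant's theorem \cite{Kos} concerns the nilradical $\mathfrak n$ of a standard parabolic subalgebra of $\mathfrak{gl}(Y)$ and the irreducible representation $F$ of highest weight $\phi$. It states that $H^p(\mathfrak n,F)$ is the sum of the irreducible representations of the Levi factor with highest weights $\sigma(\phi+\rho)-\rho$, where $\sigma$ runs over the permutations of length $p$ for which this weight is dominant for the Levi factor.

\begin{prop}
\label{prop:resolution}
The minimal injective resolution of $R^{\lambda,\mu}$ has the form
$$
0\rightarrow R^{\lambda,\mu}\rightarrow I^{\lambda,\mu}\rightarrow\bigoplus_{|\nu|=1}I^{\lambda[\nu],\mu[\nu]}\rightarrow\bigoplus_{|\nu|=2}I^{\lambda[\nu],\mu[\nu]}\rightarrow\cdots.
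$$
\end{prop}

\begin{proof}
By (\ref{eqn:minimal}) and (\ref{eqn:koszul}), we have to compute the cohomology of the Koszul complex of $R^{\lambda,\mu}$. Take vector spaces $U$ and $W$ with bases $(x_i)$ and $(y_j)$, of dimensions $a\geq\lambda_1$ and $b\geq\mu_1$. For a $\kk(\tfb)$-module $X$, let $X^\flat$ be its Schur functor evaluated on $U$ and $W$ placed in {\em odd} parity, so that
$$
X^\flat=\bigoplus_{\alpha,\beta}[X]_{\alpha,\beta}\otimes\schur_{\alpha'}U\otimes\schur_{\beta'}W.
$$
This is an exact, symmetric monoidal functor to super vector spaces, and $P^\flat=U\otimes W$ is even. If $X$ is a $\kk\dwb$-module, its Koszul complex therefore becomes $\Lambda^*(U\otimes W)\otimes X^\flat$, with differential $\sum(x_i\otimes y_j)\wedge\Delta_{ij}$. Here $\Delta_{ij}$ contracts a pair of slots that carry $x_i$ and $y_j$. This is the cochain complex of the abelian Lie algebra $\mathfrak n=\hom(U,W^\sharp)$ with coefficients in $X^\flat$.

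Now take $X=T(V)$ and set $Y=W^\sharp\oplus U$. Then
$$
T(V)^\flat=\Lambda^*(V\otimes U)\otimes\Lambda^*(V^\sharp\otimes W)\cong\Lambda^*(V\otimes Y)\otimes\det(V)^{-b}\otimes\det(W)^n.
$$
For a basis $(e_c)$ of $V$, the operator $\Delta_{ij}$ is $\sum_c\partial_{e_c^\sharp\otimes y_j}\partial_{e_c\otimes x_i}$, up to a sign convention. The displayed isomorphism turns $\partial_{e_c^\sharp\otimes y_j}$ into multiplication by $e_c\otimes y_j^\sharp$. So $\Delta_{ij}$ acts as the matrix unit $x_i\mapsto y_j^\sharp$ of $\mathfrak{gl}(Y)$, and $\mathfrak n$ acts as the nilradical of the parabolic subalgebra stabilizing $W^\sharp$.

By skew Howe duality, $(R^{\lambda,\mu})^\flat\cong F\otimes\det(W)^n$, where $F=\schur_{\theta'}Y$ and $\schur_\theta V=V_{\lambda,\mu}\otimes\det(V)^b$. The highest weight of $F$ is
$$
\phi=\theta'=\big(h(b-1),\ldots,h(0)\mid h(-1),\ldots,h(-a)\big).
$$
Take $\rho=(b-1,\ldots,0\mid-1,\ldots,-a)$. The entries of $\phi+\rho$ are then $h(t)+t$, for $t$ decreasing from $b-1$ to $-a$.

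A permutation in Kostant's theorem amounts to a division of these indices $t$ between $U$ and $W^\sharp$. The divisions correspond to the partitions $\nu$ with $\nu_1\leq a$ and $\ell(\nu)\leq b$: the space $U$ receives the indices $\nu'_i-i$ for $i\leq a$, and $W^\sharp$ receives the indices $j-1-\nu_j$ for $j\leq b$ \cite[I.1.7]{Mac}. The length is the number of pairs $(i,j)$ with $\nu'_i-i>j-1-\nu_j$, which is $|\nu|$. After subtracting $\rho$, the entries for $U$ are $\lambda[\nu]'_i$ and those for $W^\sharp$ are $n-\mu[\nu]'_j$. Taking the factor $\det(W)^n$ into account, we obtain
$$
H^p\big(\mathfrak n,(R^{\lambda,\mu})^\flat\big)\cong\bigoplus_{|\nu|=p}\schur_{\lambda[\nu]'}U\otimes\schur_{\mu[\nu]'}W.
$$
(The terms with $\nu_1>a$ or $\ell(\nu)>b$ are zero.) Since $a$ and $b$ can be arbitrarily large, this determines all the groups (\ref{eqn:koszul}).
\end{proof}

\begin{rem}
\label{rem:credit}
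Proposition \ref{prop:resolution} is a reformulation of known results. The corresponding $\mathrm{Tor}$ groups over $S^*(U\otimes W)$ are calculated by Sam, Snowden and Weyman \cite[Section 5]{SSW}, and they describe the derived specialization functor of Sam and Snowden \cite[Section 3.4]{SS}. See also Enright and Willenbring \cite{EW} for resolutions arising from Howe duality. We have included a proof because it gives the formula (\ref{eqn:modify}) directly.
\end{rem}

\section{From graph complexes to Chevalley-Eilenberg complexes}
\label{sect:comparison}

We now apply $\kz(-,M)$ to the resolution of the previous section. Unless otherwise stated, the results hold in both the plain and the wheeled case.

\subsection{The trace map and the spectral sequence}

Since $C(V)\cong\kz(T(V),M)$, we have $C_{\lambda,\mu}(V)\cong\kz(R^{\lambda,\mu},M)$.

\begin{defn}
The {\em trace map} $\tr\colon C_{\lambda,\mu}(V)\rightarrow G_{\lambda,\mu}$ is the map induced by the injective envelope $R^{\lambda,\mu}\hookrightarrow I^{\lambda,\mu}$.
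\end{defn}

Concretely, it sends a chain to the sum over all ways of joining outputs to inputs, weighted by the corresponding contractions of tensors. It is the counterpart for operads of the trace map of Conant, Kassabov and Vogtmann \cite{CKV}.

\begin{thm}
\label{thm:resolution}
There is an exact sequence of complexes, natural in $\opd$,
$$
0\rightarrow C_{\lambda,\mu}(V)\stackrel{\tr}{\longrightarrow}G^0\rightarrow G^1\rightarrow\cdots,
\qquad
G^p:=\bigoplus_{|\nu|=p}G_{\lambda[\nu],\mu[\nu]}.
$$
If $\opd$ is graded by positive weights, then in each weight there is a finite spectral sequence $E^1_{-p,q}=H_q(G^p)\Rightarrow H_{q-p}(C_{\lambda,\mu}(V))$, with edge map induced by $\tr$.
\end{thm}

\begin{proof}
Apply the exact functor $\kz(-,M)$ to Proposition \ref{prop:resolution} and use (\ref{eqn:CG}). The resolution does not depend on $\opd$, which gives naturality.

Suppose that $\opd$ has positive weights. A graph of degree $q$ has weight at least $q$, and $G^p_q=0$ for $q<p$. In weight $w$, the double complex $G^p_q$ is thus supported on $0\leq p\leq q\leq w$. Its total complex, graded by $q-p$, is quasi-isomorphic to $C_{\lambda,\mu}(V)$, and we filter it by $p$.
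\end{proof}

\subsection{The stable range}

\begin{thm}
\label{thm:range}
The trace map is injective, and it is bijective on chains of degree $\leq D$. Hence it induces an isomorphism on $H_d$ for $d<D$ and a surjection on $H_D$.
\end{thm}

\begin{proof}
The cokernel of $\tr$ embeds in $G^1=G_{\lambda[1],\mu[1]}$. This vanishes in degrees less than $|\mu[1]|$, which is $D+1$ by Lemma \ref{lem:combinatorics}. Conclude by the long exact sequence in homology.
\end{proof}

Letting $n$ tend to infinity recovers the identification of the stable multiplicities with hairy graph homology given by \cite{Dot,Pow}. For some operads, the same argument gives a range that is uniform in $(\lambda,\mu)$.

\begin{cor}
\label{cor:rows}
Consider the plain case and suppose that $\opd$ has at most $r$ rows. If $n\geq(r+1)(d+1)-1$, then $\tr$ induces an isomorphism on $H_d$ for all $(\lambda,\mu)$.
\end{cor}

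\begin{proof}
Suppose that $G^1_q\neq0$. The $\sym_a$-module $M(a,q)$ has at most $rq$ rows, so (\ref{eqn:LR}) and the description of $I^{\alpha,\beta}$ give $\ell(\lambda[1])\leq rq$. Also $\ell(\mu[1])\leq q$. On the other hand,
$$
\ell(\lambda[1])+\ell(\mu[1])=2n+2-\ell(\lambda)-\ell(\mu)\geq n+2.
$$
So $(r+1)q\geq n+2$, and $G^1$ vanishes in degrees $\leq d+1$.
\end{proof}

For $\opd=\com$ we have $r=1$. Thus Fuchs' theorem \cite{Fuc}, that $H_d$ of the Lie algebra $L_1(n)$ of vector fields is stably concentrated in weight $d$, holds in all weights at once for $n\geq2d+1$.

\begin{rem}
The spectral sequence of Theorem \ref{thm:resolution} need not converge without the hypothesis on weights. For $\opd=\kk$ in arity one, the plain complex $C(V)$ computes $H_*(\mathfrak{gl}(V))$, on which $\GL(V)$ acts trivially. By Theorem \ref{thm:range}, $G_{\alpha,\beta}$ is then acyclic unless $\alpha=\beta=\emptyset$, so convergence would make $H_*(\mathfrak{gl}(V))$ independent of $n$.
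\end{rem}

\section{Free operads}
\label{sect:free}

For free operads, the wheeled homology can be computed in every dimension. This supplies the examples for our optimality statements.

\subsection{The homology in every dimension}

Let $\opd$ be the free non-unital operad on a $\kk\fb$-module $E$, which we regard as supported on the objects $(m,1)$ of $\tfb$. In this subsection we work in the wheeled case, and the weight is the number of generators.

\begin{lem}
\label{lem:free}
The inclusion of the edgeless graphs decorated by $E$ induces $H_*(G)\cong\Lambda^*_\circledcirc E$. Thus $H_*(B)=E$, placed in degree one, and $H_*(\Bw)=0$.
\end{lem}

\begin{proof}
The operad $\opd$ is spanned by rooted trees decorated by $E$. Likewise, $|\partial\opd|$ is spanned by the connected $E$-decorated graphs that contain a directed cycle. Expanding the vertex decorations, we see that $G$ is spanned by pairs $(\Gamma,S)$. Here $\Gamma$ is an $E$-decorated graph in which every vertex has one output, and $S$ is the subset of its edges that are not absorbed in a decoration. The differential is a signed sum over the ways of deleting an element of $S$.

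Thus $G$ is a direct sum, over the underlying graphs $\Gamma$, of the coinvariants under $\mathrm{Aut}(\Gamma)$ of a complex indexed by the subsets $S$. If $\Gamma$ has an edge $e$, this complex is the cone of the isomorphism that deletes $e$ from $S$. It is therefore acyclic, and so are its coinvariants.
\end{proof}

\begin{thm}
\label{thm:free}
For all $n$, $\lambda$, $\mu$ and $d$, there is an isomorphism
$$
H_d(C_{\lambda,\mu}(V))\cong\bigoplus_{u(\nu)=d}[\Lambda^*_\circledcirc E]_{\lambda[\nu],\mu[\nu]}.
$$
The kernel of the trace map is the sum of the terms with $\nu\neq\emptyset$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:free}, $H_*(G_{\alpha,\beta})=[\Lambda^*_\circledcirc E]_{\alpha,\beta}$ is concentrated in degree $|\beta|$ and weight $|\beta|$. In each weight, the spectral sequence of Theorem \ref{thm:resolution} therefore has a single row. Its classes come from the socles of the modules $I^{\alpha,\beta}$, on which the differential of a minimal injective resolution vanishes. So $E^1=E^\infty$. The term indexed by $\nu$ has total degree $|\mu[\nu]|-|\nu|=u(\nu)$.
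\end{proof}

\subsection{Optimality of the stable range}

\begin{prop}
\label{prop:optimal}
For every $(n,\lambda,\mu)$, there is an operad for which the wheeled trace map is not injective on $H_D$, and an operad for which the plain trace map is not surjective on $H_{D+1}$.
\end{prop}

\begin{proof}
Choose $a_0,\ldots,a_D\in\nat$ with sum $|\lambda[1]|$, and let $E$ be given by $E(U)=\bigoplus_iU^{\otimes a_i}$. Then $\Lambda^{D+1}(E(U)\otimes W)$ contains $U^{\otimes|\lambda[1]|}\otimes W^{\otimes(D+1)}$. Since $|\mu[1]|=D+1$, this shows that $[\Lambda^*_\circledcirc E]_{\lambda[1],\mu[1]}\neq0$. Theorem \ref{thm:free} now gives the first statement for the free operad on $E$, since $u((1))=D$.

For the second, take $\opd=E$ with zero composition, so that all the plain complexes have zero differential. By Lemma \ref{lem:combinatorics}, $G^2$ vanishes in degree $D+1$. The cokernel of $\tr$ in this degree is therefore $G^1_{D+1}=[\Lambda^*_\circledcirc E]_{\lambda[1],\mu[1]}$, which is non-zero.
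\end{proof}

\section{Binary operads}
\label{sect:binary}

In this section, $\opd$ vanishes in arities $0$ and $1$ and is generated by the finite-dimensional space $E=\opd(2)$. Thus $H_1(B)=E$. The weight of $\opd(m)$ is $m-1$, so that $C_{\lambda,\mu}(V)$ and $G_{\lambda,\mu}$ have weight $|\lambda|-|\mu|$. Set $\widetilde E:=E\otimes\sgn_2$ and $N(k):=\dim\widetilde E(\kk^k)$.

\subsection{Narrow operads}

\begin{defn}
\label{defn:narrow}
The operad $\opd$ is {\em narrow} (in the plain, respectively the wheeled, case) if
\begin{enumerate}
\item $H_j(B)$ has at most $3(j-1)$ rows, for all $j\geq2$;
\item $H_j(\Bw)$ has at most $3j$ rows, for all $j\geq1$.
\end{enumerate}
\end{defn}

The first condition holds if $\opd$ is Koszul, since $H_j(B)$ then lies in arity $j+1$.

\begin{exam}
\label{exam:wheeled}
In the wheeled case, $\opd$ is narrow if its wheeled completion is Koszul, which means that $H_*(B)$ and $H_*(\Bw)$ are concentrated in degree equal to the weight. By (\ref{eqn:components}), the same then holds for $H_*(G)$. This is the case for $\lie$, by Merkulov \cite{Mer} (here $H_*(\Bw)=0$), and for $\ass$ and $\com$, by Markl, Merkulov and Shadrin \cite[Theorems A and B]{MMS}. It is also the case for free binary operads, by Lemma \ref{lem:free}.
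\end{exam}

\begin{exam}
\label{exam:plain}
In the plain case, we use the following theorem of Dotsenko \cite{Dot}. Adjoin a unit to $\opd$, and suppose that its derivative is free as a right module, with twisted algebra of indecomposables $\kk\oplus A$. Then $H_j(\Bw)$ is the cyclic homology $HC_{j-1}(A)$, and hence a subquotient of $A^{\otimes j}$.

The freeness hypothesis holds for $\lie$, $\ass$ and $\com$. The algebra $\kk\oplus A(U)$ is respectively $S^*U$ (by the Poincar\'e-Birkhoff-Witt theorem), $(\kk\oplus U)^{\otimes2}$ and $\kk\oplus U$. Each has at most two rows, so these operads are narrow. For $\lie$, we obtain $H_1(\Bw)(U)=\bigoplus_{w\geq1}S^wU$.
\end{exam}

\subsection{A vanishing theorem for the $E^1$-page}

The following lemma bounds the columns of the partitions that occur in hairy graph homology. It is here that the generators have to be binary.

\begin{lem}
\label{lem:columns}
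Let $\opd$ be narrow and suppose that $H_q(G_{\alpha,\beta})\neq0$. Set $e:=q-|\beta|$. Then $e\geq0$ and, for all $k\geq1$,
$$
c_k(\alpha)\leq|\beta|+c_{N(k)}(\beta)+3ke.
$$
\end{lem}

\begin{proof}
In (\ref{eqn:components}), define the {\em excess} to be the homological degree minus the degree in $W$. The generators $E(U)\otimes W$ have excess zero. The remaining generators are $H_j(B)(U)\otimes W$ for $j\geq2$, of excess $j-1$, and $H_j(\Bw)(U)$ for $j\geq1$, of excess $j$. As functors of $U$, the latter have a number of rows at most three times their excess. Recall also the Cauchy formula
$$
\Lambda^*(E(U)\otimes W)\cong\bigoplus_\kappa\schur_{\kappa'}(E(U))\otimes\schur_\kappa W.
$$
Using (\ref{eqn:LR}), we find partitions $\kappa\subseteq\beta$, $\xi$ and $\eta$ such that $\schur_\xi U$ occurs in $\schur_{\kappa'}(E(U))$, $\ell(\eta)\leq3e$, and $\schur_\alpha$ occurs in $\schur_\xi\otimes\schur_\eta$. Hence $c_k(\alpha)\leq c_k(\xi)+3ke$.

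It remains to bound $c_k(\xi)$. Since $E$ has even arity, conjugation of partitions commutes with plethysm \cite[I.8, Example 1]{Mac}, so $\schur_{\xi'}U$ occurs in $\schur_{\kappa'}(\widetilde E(U))$. Take $U$ of large dimension. Then $c_k(\xi)$ is the degree of the highest weight $\xi'$ in the first $k$ coordinates.

Choose a basis of weight vectors of $\widetilde E(U)$. Exactly $N(k)$ of them have degree two in the first $k$ coordinates, and the others have degree at most one. Order the basis with these $N(k)$ vectors first. In a semistandard tableau of shape $\kappa'$, they can only occur in the first $N(k)$ rows, which contain $c_{N(k)}(\kappa)$ boxes. Therefore
$$
c_k(\xi)\leq|\kappa|+c_{N(k)}(\kappa)\leq|\beta|+c_{N(k)}(\beta).\qedhere
$$
\end{proof}

\begin{prop}
\label{prop:vanishing}
Let $\opd$ be narrow and let $\nu\neq\emptyset$. If $H_q(G_{\lambda[\nu],\mu[\nu]})\neq0$ and $q-|\nu|\leq d$, then
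$$
n\leq3d+N(\nu_1)\qquad\text{and}\qquad\lambda'_{\nu_1}\geq n-d.
$$
\end{prop}

\begin{proof}
Set $k=\nu_1\geq1$, $u=u(\nu)$ and $e=q-|\mu[\nu]|$. Both $u$ and $e$ are non-negative, and $u+e=q-|\nu|\leq d$. The second inequality thus follows from Lemma \ref{lem:combinatorics}(2).

For the first, combine Lemma \ref{lem:columns} with parts (3) and (4) of Lemma \ref{lem:combinatorics}:
$$
|\nu|+k(n-u)\ \leq\ c_k(\lambda[\nu])\ \leq\ (|\nu|+u)+(N(k)k+u)+3ke.
$$
The terms $|\nu|$ cancel. Dividing by $k$ gives
$$
n\leq u+\frac{2u}{k}+3e+N(k)\leq3d+N(k).\qedhere
$$
\end{proof}

\begin{thm}
\label{thm:binary}
Let $\opd$ be narrow and suppose that $n>3d+N(k)$, where $d,k\in\nat$.
\begin{enumerate}
\item If $\lambda_{n-d}\leq k$, then $\tr\colon H_i(C_{\lambda,\mu}(V))\rightarrow H_i(G_{\lambda,\mu})$ is bijective for $i\leq d$ and surjective for $i=d+1$.
\item If $i\leq d$ and $w<(k+1)(n-d)-d$, then
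$$
H_i(C(V))_w\cong\bigoplus_{\substack{|\lambda|-|\mu|=w\\ \ell(\lambda)+\ell(\mu)\leq n}}V_{\lambda,\mu}\otimes H_i(G_{\lambda,\mu}).
$$
\end{enumerate}
\end{thm}

\begin{proof}
Suppose that some $\nu\neq\emptyset$ contributes to the $E^1$-page of Theorem \ref{thm:resolution} in total degree $\leq d$. By Proposition \ref{prop:vanishing}, $\nu_1\leq\lambda_{n-d}\leq k$. As $N$ is non-decreasing, the same proposition gives $n\leq3d+N(k)$, contrary to the hypothesis. So the subcomplex of the total complex formed by the $G^p$ with $p\geq1$ has no homology in degrees $\leq d$. The quotient by this subcomplex is $G_{\lambda,\mu}$, and (1) follows.

For (2), both $C_{\lambda,\mu}(V)$ and $G_{\lambda,\mu}$ vanish in degrees $\leq d$ unless $|\mu|\leq d$. In that case $|\lambda|\leq w+d<(k+1)(n-d)$, which forces $\lambda_{n-d}\leq k$.
\end{proof}

\subsection{Divergence-free derivations}

The wheeled complex is related to the Lie algebra $\sder(\opd(V))=\ker(\dv)$ as follows.

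\begin{lem}
\label{lem:sder}
Let $w\geq1$, and suppose that $\dv$ is surjective in weights less than $w$. Then, in the wheeled case, $H_0(C(V))_w\cong\mathrm{coker}(\dv)_w$. If this is zero, then $H_*(\sder(\opd(V)))_w\cong H_*(C(V))_w$.
\end{lem}

\begin{proof}
The inclusion of $\sder(\opd(V))$ in the DG Lie algebra is a quasi-isomorphism in weights less than $w$. Consider the weight $w$ part of the quotient of the two Chevalley-Eilenberg complexes, and filter it by word length. Words of length at least two only involve smaller weights, so these layers are acyclic. The layer of length one has homology $\mathrm{coker}(\dv)_w$, in degree zero. Both statements follow from the long exact sequence, since the complex of $\sder(\opd(V))$ has no chains of positive weight in degrees $\leq0$.
\end{proof}

\begin{cor}
\label{cor:sder}
Suppose that the wheeled completion of $\opd$ is Koszul, and that $n>3d+N(k)$. Then $\dv$ is surjective in weights less than $(k+1)n$, and
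$$
H_d(\sder(\opd(V)))_w=0\qquad\text{for }d<w<(k+1)(n-d)-d.
$$
\end{cor}

\begin{proof}
By Example \ref{exam:wheeled}, $\opd$ is narrow and $H_i(G)$ is concentrated in weight $i$. Theorem \ref{thm:binary}, applied with $d=0$, shows that $H_0(C(V))_w=0$ for $0<w<(k+1)n$. By Lemma \ref{lem:sder} and induction on $w$, the divergence is surjective in these weights, and $C(V)$ computes the homology of $\sder(\opd(V))$ there. Now apply Theorem \ref{thm:binary} in degree $d$.
\end{proof}

For $d\leq n/4$ and $n$ large, this extends the range $w<n/3$ of \cite{Dot} to one of order $n^{3/2}$.

\subsection{Optimality of the exponent}

\begin{thm}
\label{thm:sharp}
Let $\opd$ be the free operad on $E$, and suppose that $n=N(k)\geq1$. In the wheeled case, $H_0(C(V))$ vanishes in weights $0<w<kn$ and contains $\det(V)^k$ in weight $kn$. Equivalently, the least weight in which $\dv$ is not surjective is $kn$, and its cokernel there contains $\det(V)^k$.
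\end{thm}

\begin{proof}
The function $N$ is a non-negative combination of $k(k+1)/2$ and $k(k-1)/2$, so $n>N(k-1)$. The vanishing thus follows from Corollary \ref{cor:sder} and Lemma \ref{lem:sder}.

Take $\lambda=(k^n)$ and $\mu=\emptyset$, so that $V_{\lambda,\mu}=\det(V)^k$. Then $h(t)=n$ for $t\geq-k$ and $h(t)=0$ otherwise. For $\nu=(k^n)$ we find
$$
\lambda[\nu]=(k^{2n}),\qquad\mu[\nu]=(n^k),\qquad u(\nu)=0.
$$
By Theorem \ref{thm:free} and the Cauchy formula, it suffices to show that $\schur_{(k^{2n})}U$ occurs in $\schur_{(k^n)}(E(U))$. After conjugating as in Lemma \ref{lem:columns}, we need $\schur_{((2n)^k)}U$ to occur in $\schur_{(k^n)}(\widetilde E(U))$.

This can be tested with $\dim U=k$. Then $\widetilde E(U)$ has dimension $n$, so $\schur_{(k^n)}(\widetilde E(U))=\det(\widetilde E(U))^k$. This is a character of $\GL(U)$ of degree $2nk$, hence it is $\det(U)^{2n}=\schur_{((2n)^k)}U$. The last statement follows from Lemma \ref{lem:sder}.
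\end{proof}

\begin{rem}
For $E=\kk\sym_2$, the divergence fails to be surjective in {\em every} dimension $n\geq1$. Indeed, $\partial\opd(V)$ is a free associative algebra on a space with Hilbert series $1-\sqrt{1-4nt}$. Counting cyclic words gives $\dim|\partial\opd(V)|_w\geq(4n)^w/2w$. On the other hand, $\dim\der(\opd(V))_w$ is $n^{w+2}$ times the $w$th Catalan number, so it is $O\big((4n)^ww^{-3/2}\big)$.
\end{rem}

\begin{rem}
The restriction to binary generators is necessary for a superlinear range. Consider the free operad on $E=\sgn_3$, and take $n=2t$, $\lambda=(1^n)$, $\mu=\emptyset$ and $\nu=(1^t)$. Then $\lambda[\nu]=(1^{3t})$, $\mu[\nu]=(t)$ and $u(\nu)=0$. Since $\Lambda^t(\Lambda^3U)$ surjects onto $\Lambda^{3t}U$, Theorem \ref{thm:free} shows that $\det(V)$ occurs in the wheeled $H_0(C(V))$. This is an unstable class with $|\lambda|-|\mu|=n$.
\end{rem}

\section{Derivations of free Lie algebras}
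\label{sect:lie}

In this section we prove Corollary \ref{COR:lie}. Take $\kk=\rat$ and $V=H_1(F_n;\rat)$, and write $\mathfrak d:=\der(\lie(V))$.

The $w$th term of the Andreadakis-Johnson filtration consists of the automorphisms of $F_n$ that act trivially on its quotient of nilpotency class $w$; the first term is $\IA_n$. We use the following facts, for which \cite[Section 2]{Kun} is a convenient reference.
\begin{enumerate}
\item[(a)] The Johnson homomorphism $\tau\colon\mathrm{gr}^*\IA_n\otimes\rat\rightarrow\mathfrak d$ is an injective morphism of graded Lie algebras, and it is surjective in weight one.
\item[(b)] For $w\geq2$, the divergence vanishes on the image of $\tau_w$.
\end{enumerate}
Statement (b) is part of the theorem of Satoh and Darn\'e for $n\geq w+2$. It then holds for all $n$: extend automorphisms by the identity on additional generators, which is compatible with $\tau$ and $\dv$ and induces an injection on cyclic words.

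\begin{proof}[Proof of Corollary \ref{COR:lie}]
For $\lie$ we have $N(k)=k(k+1)/2$, so the hypotheses are those of Theorem \ref{thm:binary} with $d=1$.

Let $\mathfrak t\subseteq\mathfrak d$ be the Lie subalgebra generated by $\mathfrak d_1$. By (a), $\mathfrak t_w$ is spanned by the image under $\tau_w$ of the $w$th term of the lower central series of $\IA_n$. By Corollary \ref{cor:sder}, the divergence is surjective in weight $w$, and $H_1(\sder(\lie(V)))$ vanishes in weights $2,\ldots,w$. So $\sder(\lie(V))$ is generated, up to weight $w$, by its elements of weight one. Together with (b), this gives
$$
\ker(\dv)_w\subseteq\mathfrak t_w\subseteq\mathrm{im}(\tau_w)\subseteq\ker(\dv)_w.
$$
All these inclusions are therefore equalities, which proves (1) and (2).

For (3), consider the plain case. By (\ref{eqn:components}) and Example \ref{exam:plain},
$$
H_1(G)[U,W]\cong(\Lambda^2U\otimes W)\oplus\bigoplus_{j\geq1}S^jU.
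$$
In weight $w\geq2$, only $(\lambda,\mu)=((w),\emptyset)$ occurs, and it has multiplicity one. Theorem \ref{thm:binary}(2) then gives $H_1(\mathfrak d)_w\cong S^wV$.
\end{proof}

\end{document}
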